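\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{asm}[thm]{Assumption}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\renewcommand{\thelem}{A.\arabic{lem}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LPN}{\mathrm{LPN}}
\newcommand{\NC}{\mathrm{NC}}

\begin{document}

\begin{center}
{\LARGE\bf Pseudorandomness of MDPC and Matrix NTRU Keys\\[4pt] via Noisy Linear Equations}
\vskip 5mm
Claude. Autonomous unpublished manuscript
\vskip 5mm
ABSTRACT
\end{center}

This paper shows that a random invertible mixture of independent sparse or small sources over a finite ring is pseudorandom under the standard learning parity with noise (LPN) or learning with errors (LWE) assumption.
Such mixtures are the public keys of the McEliece cryptosystem with moderate density parity-check (MDPC) codes, and of the matrix and module versions of NTRU. Their pseudorandomness has so far been a separate hypothesis.
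For constant rate, length $n$ and odd check weight $w$, we prove that distinguishing an MDPC code from a random code is at least as hard as solving LPN in dimension $\Theta(w\log(n/w))$ with noise rate $w/n$.
No polynomial-time algorithm is known for this problem when $w/\sqrt n\to\infty$.
We deduce that the MDPC cryptosystem, without quasi-cyclic structure, is one-way under low-noise LPN alone.
We also reduce LWE to decisional matrix NTRU and its inhomogeneous variant, which gives both problems worst-case hardness, and we reduce Ring-LWE to module NTRU of constant rank.
The proofs replace the sources by uniform ones in succession, after embedding a given random code in the span of the remaining sources.

\section{Introduction}

Many public-key cryptosystems hide a good basis of a linear space by publishing an arbitrary one.
The secret basis consists of sparse or short vectors and makes decoding easy.
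Security proofs for such systems usually assume that decoding is hard for a random space, and also that the published space looks random.
The first assumption has been studied for decades. The second is specific to each system, and it can fail, as it does for Goppa codes of high rate (Faug\`ere et al., 2013).

In the simplest construction the secret vectors are drawn independently. The public key is then equivalent to
\begin{equation}\label{model}
Y=MS,
\end{equation}
in which $S$ is a $d\times n$ matrix with independent rows over a finite ring, and $M$ is a uniformly random invertible \emph{mixing matrix}.
This model appears in three lines of work.

When the rows are binary vectors of weight $w$, the kernel of $S$ is a moderate density parity-check (MDPC) code.
Misoczki et al.\ (2013) proposed these codes, with $w$ of order $\sqrt{n\log n}$, for the cryptosystem of McEliece (1978).
Their security argument relies on the hypothesis that recognizing an MDPC code is no easier than deciding whether a code has a word of low weight.
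To our knowledge, the pseudorandomness of these keys has not been derived from the hardness of decoding random codes, except in the trivial range in which the keys are statistically uniform.

When $S=(F\mid E)$ has small entries modulo $q$, the matrix $F^{-1}E$ is a matrix or module version of the NTRU key of Hoffstein et al.\ (1998); see Cheon et al.\ (2019) and Chuengsatiansup et al.\ (2020).
The key is statistically uniform when the entries are large enough (Stehl\'e and Steinfeld, 2011; Chuengsatiansup et al., 2020), which for square $E$ requires size about $\sqrt q$.
For smaller entries, Pellet-Mary and Stehl\'e (2021) and Felderhoff et al.\ (2022) relate search versions of NTRU, with specially constructed key distributions, to problems on ideal and module lattices.
Genise et al.\ (2019) introduced an inhomogeneous matrix version for homomorphic encryption. They did not know how to base it on LWE, and related it to LWE only in the presence of a trapdoor oracle.

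Finally, Equation (\ref{model}) is the model of independent component analysis (ICA) over a finite field (Yeredor, 2011). The exact separation methods reviewed by Painsky et al.\ (2018) take time exponential in $d$.

We prove hardness for all three problems by one argument.
If the row space of $S$ contains a uniformly random code, then any further source can be masked by a random codeword, and becomes an instance of LPN or LWE.
This fact is familiar from constructions in which short vectors are accompanied by additional uniform ones (Alekhnovich, 2003; Micciancio and Peikert, 2012).
Equation (\ref{model}) has no uniform rows.
We observe that half of the sources already span a random code, and that they can be sampled so as to span a \emph{prescribed} one.
This code makes some of the other sources look uniform, and those sources then do the same for all the rest.

The sampling step has precedents. Boneh et al.\ (2013), Jain et al.\ (2024) and Bangachev et al.\ (2024) use gadget matrices to reduce standard noisy equations to equations with short or sparse coefficients.
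Their constructions produce independent columns.
The columns of an MDPC matrix are dependent because each row has weight exactly $w$, and for this case we give a new construction based on weight-preserving swaps.

In Section 2 we introduce the testing problems, describe the reduction and state the main results.
In Section 3 we apply them to the MDPC cryptosystem, to NTRU and to ICA.
Section 4 describes what remains open, and the proofs of the results in Section 2 are in the Appendix.

\section{Methodology}

Let $R$ be a finite commutative ring, let $V$ be a submodule of the row vectors $R^n$, and let $P$ be a distribution on a coset of $V$.
Let $Q$ be the uniform distribution on the same coset.
We write $P^d$ for the law of a matrix with $d$ independent rows from $P$, and $V^k$ for the set of matrices with $k$ rows in $V$.
We consider two kinds of sources.

\emph{Fixed-weight sources.} Here $R=\F_2$, the law $P$ is uniform on the vectors of weight $w$, and $V$ is the space of vectors of even weight. We put $p=w/n$.

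\emph{Sources with iid entries.} Here $R=\Z_q[x]/(f)$, in which $q$ is a prime power and $f$ is monic of degree $N$, and $V=R^n$. Under $P$, the $nN$ coefficients of a row are iid from an efficiently samplable law $\chi$ on $\Z_q$. The case $N=1$ is $R=\Z_q$.

In asymptotic statements, all dimensions and $\log q$ are polynomially bounded in a security parameter.
An algorithm is \emph{efficient} if it has polynomial circuit size, and a quantity is \emph{negligible} if it decays faster than every inverse polynomial.
As usual, we ignore the exponentially small errors of sampling with finite precision.

\subsection{Parameterization and Invariance}

A \emph{test} is a randomized algorithm that accepts or rejects its input. Its \emph{advantage} between two distributions is the absolute difference of its acceptance probabilities.
We call a test on $d\times n$ matrices \emph{invariant} if it accepts $X$ and $TX$ with the same probability, for every $X$ and every invertible $T$.

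Any test applied to $Y$ in Equation (\ref{model}) defines an invariant test of $S$.
So does any test applied to the systematic form of $S$, or to a random basis of its kernel.
Results for invariant tests therefore cover all the usual forms of the public key.

\subsection{Testing One Source Against a Random Code}

Let $A\in V^k$ and the row vector $t\in R^k$ be uniform and independent.
The \emph{noisy codeword problem} $\NC_k(P)$ is to decide from $(A,\,tA+e)$ whether the independent vector $e$ was drawn from $P$ or from $Q$.
In the second case $tA+e$ has law $Q$ and is independent of $A$.

For sources with iid entries this is the standard decisional LWE problem over $R$, with dimension $k$, $n$ samples and error law $\chi$.
It is called Module-LWE when $N>1$, and Ring-LWE when in addition $k=1$.

For fixed-weight sources we reduce further, to the search problem $\LPN(k,n,p)$.
In this problem $A\in\F_2^{k\times n}$ and $t\in\F_2^k$ are uniform, $e$ has iid Bernoulli$(p)$ entries, and the goal is to find $t$ from $(A,\,tA+e)$.

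\begin{asm}[LPN with noise rate $\eta$]\label{lpn}
For every polynomial $n(k)$, every efficient algorithm solves $\LPN(k,n(k),\eta(k))$ with probability negligible in $k$.
\end{asm}

The assumption for one rate implies it for all larger rates up to $1/2$, since noise can be added.
It fails when $k\eta=O(\log k)$, by Gaussian elimination, and no polynomial-time algorithm is known when $k\eta/\log k\to\infty$.
Common choices are a constant (Blum et al., 1993), $\eta=k^{-1/2}$ (Alekhnovich, 2003), and $\eta$ of order $(\log k)^2/k$ (Brakerski et al., 2019).

\subsection{Testing All Sources via Embedded Codes}

An \emph{$(r,k,\delta)$-embedding} for $P$ is a randomized polynomial-time algorithm that maps $A\in V^k$ to matrices $X\in R^{r\times n}$ and $G\in R^{k\times r}$ such that, for uniform $A$,
\[
d_{\mathrm{TV}}(\text{law of }X,\;P^r)+\Pr(GX\ne A)\le\delta .
\]
Thus $X$ looks like $r$ genuine sources, and its row space contains the given code.

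\begin{thm}\label{chain}
Suppose that $P$ has an $(r,k,\delta)$-embedding and that $d\ge r+k+1$. If $V=R^n$, then $d\ge r+k$ suffices.
If an invariant test has advantage $\varepsilon$ between $P^d$ and $Q^d$, then one call to it and polynomial additional time give advantage at least $\varepsilon/d-2\delta$ for $\NC_k(P)$.
\end{thm}

The proof splits a joint hypothesis into successive comparisons of one component with others.
This is the hybrid argument of Goldwasser and Micali (1984); Matteson and Tsay (2013) use a telescoping sum of the same kind for mutual independence in ICA.

\subsection{Construction of the Embeddings}

The discrete Gaussian law of width $\sigma$ on a discrete set gives the point $z$ mass proportional to $\exp(-\pi|z|^2/\sigma^2)$.

\begin{thm}\label{embed}
The following embeddings exist.
\begin{enumerate}
\item[(i)] Consider fixed-weight sources with $p\le1/32$, and let $\beta=\lfloor\log_2(1/(8p))\rfloor$. If $2^\beta$ divides $r$ and $\kappa$ is an integer with $1\le\kappa\le rp/400$, there is an
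$\big(r,\,(\beta-1)\kappa,\,3\beta n\exp(-rp/300)\big)$-embedding.

\item[(ii)] Consider iid entries with $\chi(0),\chi(1)\ge\alpha/2>0$. Let $\ell=\lceil\log_2q\rceil$ and $L=\lceil\ln(2\ell)/\alpha\rceil$. For every $k$ there is an $(11k\ell L,\,k,\,nN2^{-k})$-embedding.

\item[(iii)] Consider iid entries in which $\chi$ is the discrete Gaussian on $\Z$ of width $\sigma$, reduced modulo $q$. Suppose that integers $B\ge2$ and $\ell$, and a number $\zeta\in(0,1/2]$, satisfy $B^\ell\ge q$ and $\sigma\ge B\sqrt{\ln(4\ell/\zeta)}$. For every $k$ there is a $(k\ell,\,k,\,2\zeta knN)$-embedding.
\end{enumerate}
In (ii) and (iii), the matrix $G$ is chosen before $A$ is read.
\end{thm}

Part (iii) is the gadget sampling of Micciancio and Peikert (2012), as used by Boneh et al.\ (2013).
The dimension in part (i) is optimal up to a constant factor when $r\le n/2$.
Indeed, if $\delta\le1/2$, then counting the pairs $(X,G)$ gives $2^{k(n-1)-1}\le\binom nw^r2^{kr}$, so that $k=O(rp\log(1/p))$.

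\subsection{Pseudorandomness of the Mixtures}

Our main result for fixed-weight sources is an unconditional reduction from decoding a random linear code.

\begin{thm}\label{mdpc}
Consider fixed-weight sources with $p\le1/32$ and $1200/p\le d\le n$, and let
\begin{equation}\label{kdef}
k=\lfloor dp/1200\rfloor\,\big(\lfloor\log_2(1/p)\rfloor-4\big).
\end{equation}
Suppose that an invariant test has advantage $\varepsilon\ge12n^3\exp(-dp/900)$ between $P^d$ and $Q^d$.
Then $\LPN(k,n,p)$ can be solved with probability at least $(\varepsilon/n)^{c}$, using at most $(n/\varepsilon)^{c}$ steps and calls to the test, in which $c$ is an absolute constant.
If $w$ is odd, every invariant test has advantage at most $2^{-d}$ between $Q^d$ and a uniform matrix.
\end{thm}

When $w$ is even, the code always contains the all-ones vector, and the theorem compares it with a random code that has this property.

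\begin{cor}\label{asymp}
Fix $\rho\in(0,1)$ and let $d=\lfloor\rho n\rfloor$. Let $w$ be odd with $\sqrt n\le w\le n/32$, and let $k=\Theta(w\log(n/w))$ be given by Equation (\ref{kdef}).
If Assumption \ref{lpn} holds and $w/n\ge\eta(k)$ for all large $n$, then every efficient invariant test has negligible advantage between $P^d$ and a uniform $d\times n$ matrix.
\end{cor}

For $\eta=k^{-\gamma}$ with $0<\gamma<1$, the corollary covers all odd $w$ with $n^{1/(1+\gamma)}\le w=o(n)$, because then $k\ge w$ for large $n$.
In particular, the rate $k^{-1/2}$ covers $w\ge n^{2/3}$.
For the weights $w=\Theta(\sqrt{n\log n})$ of Misoczki et al.\ (2013), the required rate is of order $(\log k)^2/k$.
More generally, $kp/\log k\to\infty$ whenever $w/\sqrt n\to\infty$.
For $w=o(n)$ the secret has $o(n^2)$ bits, so the code is statistically far from random.

For iid entries we may also shift the sources by known vectors.

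\begin{thm}\label{iid}
Let $(r,k,\delta)$ be as in part (ii) or (iii) of Theorem \ref{embed}, let $d\ge r+k$, and fix $C\in R^{d\times n}$.
Suppose that an invariant test has advantage $\varepsilon$ between $S+C$, with $S\sim P^d$, and a uniform matrix.
Then one call to it and polynomial additional time give advantage at least $\varepsilon/d-2\delta$ for decisional LWE over $R$ with dimension $k$, $n$ samples and error law $\chi$.
\end{thm}

\section{Application}

\subsection{The MDPC Cryptosystem}

The secret key is a matrix $S\sim P^d$ of fixed-weight sources. The public key is a matrix $K$ whose rows are a uniformly random basis of the kernel of $S$.
A message $x$ is encrypted as $xK+e$, in which $e$ is uniform of weight $\tau=\lfloor n/(4w)\rfloor$.
The receiver computes the syndrome of the ciphertext and estimates $e_j$ by the majority of the syndrome bits whose checks contain position $j$.
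Tillich (2018) gives a finer analysis of this decoder than we need.

\begin{thm}\label{mceliece}
Under the conditions of Corollary \ref{asymp}, decryption fails with probability at most $n\exp(-dp/8)$ over the key and the error.
If also $\tau/n\ge\eta(n-d)$ for all large $n$, then every efficient algorithm recovers a uniform message from the public key and the ciphertext with negligible probability.
\end{thm}

\begin{proof}
Fix $e$ and $j$. Put $W_i=0$ if row $i$ does not contain $j$. Otherwise put $W_i=-1$ if the row contains an error position other than $j$, and $W_i=1$ if it does not.
Given $W_i\ne0$, the value $-1$ has probability at most $\tau p\le1/4$. Hence
\[
\mathrm E\,3^{-W_i/2}\le1-p+p\sqrt3/2\le\exp(-p/8).
\]
The estimate of $e_j$ is correct if $\sum_iW_i>0$. Markov's inequality and a union bound over $j$ prove the first claim.

Given an attacker, define a test that chooses a random basis of the kernel of its input, encrypts a uniform message, and accepts if the attacker recovers it.
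This test is invariant. By Corollary \ref{asymp}, its acceptance probability changes negligibly when $S$ is replaced by a uniform matrix.
The key $K$ is then within total variation distance $2^{d-n}+2^{-d}$ of a uniform $(n-d)\times n$ matrix.
A vector of Bernoulli$(\tau/n)$ entries has weight exactly $\tau$ with probability at least $1/(n+1)$.
A non-negligible success probability would therefore give one for $\LPN(n-d,n,\tau/n)$, contrary to Assumption \ref{lpn}.
\end{proof}

A single assumption thus protects both the key and the message.
For $w=\Theta(\sqrt{n\log n})$ it is LPN with a noise rate of order $(\log k)^2/k$.
For $w=\Theta(n^a)$, the rate $k^{-\gamma}$ suffices when $1/(1+\gamma)<a<\gamma$.
For example, the system with $w=\Theta(n^{5/8})$ is one-way under LPN with noise rate $k^{-2/3}$.

\subsection{Matrix and Module NTRU}

Let $S=(F\mid E)$ have iid entries, and condition the $d\times d$ block $F$ on being invertible.
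For a fixed matrix $C_0$, the public key is $F^{-1}(E+C_0)$.
The choice $C_0=0$ gives matrix NTRU when $N=1$ and module NTRU of rank $d$ when $N>1$.
Up to signs, taking $C_0$ to be a gadget matrix gives the inhomogeneous problem of Genise et al.\ (2019).

Let $\pi_R$ be the probability that a uniform $d\times d$ matrix over $R$ is invertible.
Reduction modulo the maximal ideals shows that $\pi_R\ge1/4$ if $N=1$, and that $\pi_R\ge1-N/(q-1)$ if $q$ is prime.

\begin{thm}\label{ntru}
Let $(r,k,\delta)$ and $d$ be as in Theorem \ref{iid}.
A test with advantage $\varepsilon$ between $F^{-1}(E+C_0)$ and a uniform matrix gives, with polynomial additional time, advantage at least $\pi_R\varepsilon/(2d)-2\delta$ for decisional LWE over $R$ with dimension $k$, $n$ samples and error law $\chi$.
\end{thm}

\begin{proof}
Consider two invariant tests of a matrix $(X_1\mid X_2)$. The first accepts if $X_1$ is invertible. The second accepts if $X_1$ is invertible and the given test accepts $X_1^{-1}X_2$.
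Let $\pi_\chi$ be the unconditional probability that $F$ is invertible, and let $a$ and $a'$ be the acceptance probabilities of the given test on a key and on a uniform matrix.
Between $S+(0\mid C_0)$, without conditioning, and a uniform matrix, the two tests have advantages $|\pi_\chi-\pi_R|$ and $|\pi_\chi a-\pi_Ra'|$.
Their sum is at least $\pi_R|a-a'|=\pi_R\varepsilon$. Apply Theorem \ref{iid} to the better of the two.
\end{proof}

First let $N=1$, let $q=\Theta(d^{a})$ be prime, and let $\chi$ be Gaussian of width $\sigma=d^{b}$, for constants $1/2<b<a$.
In Theorem \ref{embed}(iii) take $\zeta=\exp(-\ln^2d)$ and $B=\lfloor\sigma/(2\ln d)\rfloor$.
Then $\ell$ can be taken constant, $k=\lfloor d/(\ell+1)\rfloor=\Theta(d)$, and $\delta$ is negligible.
For prime $q$ polynomial in $k$ and $3\sqrt k\le\sigma<q$, an efficient test for decisional LWE yields an efficient quantum algorithm that approximates the shortest independent vectors problem within $\widetilde O(kq/\sigma)$ on every lattice of dimension $k$ (Regev, 2009; see Peikert, 2010, for the passage to discrete errors).
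Hence matrix NTRU and its inhomogeneous variant have this worst-case hardness, for any polynomial number of columns.
This includes the range $b<a/2$, in which a square key is statistically far from uniform.

Next fix $\ell$, let $N$ be the security parameter, and let $q>2N$ be prime.
With $k=1$, Ring-LWE implies the pseudorandomness of module NTRU keys of every rank $d\ge\ell+1$, provided that $\sigma\ge2\lceil q^{1/\ell}\rceil\ln N$.
For square keys and large $q$, this goes below the statistical threshold $\sqrt q$ already at rank four.

Finally, for uniform binary or ternary entries, Theorem \ref{embed}(ii) gives a reduction from LWE with the same error law in dimension $k=\Theta(d/(\log q\log\log q))$.

\subsection{Independent Component Analysis over $\F_2$}

If one source is biased and the others are uniform, binary ICA is plainly a form of LPN.
The next result shows that the problem remains hard when all sources have the same strong bias.

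\begin{cor}
Fix $p\in(0,1/2)$ and suppose that Assumption \ref{lpn} holds with $\eta=p$.
Let $S$ have iid Bernoulli$(p)$ entries, and let $n$ be any polynomial in $d$.
Then every efficient test has negligible advantage between $Y=MS$ and a uniform matrix, and every efficient algorithm finds a row of $M^{-1}$ from $Y$ with negligible probability.
\end{cor}

\begin{proof}
Apply Theorem \ref{iid} with $q=2$, $\alpha=2p$ and $k=\Theta(d)$. The decision and search versions of LPN at a constant rate are polynomially equivalent (Blum et al., 1993; Applebaum et al., 2009). This proves the first claim.
A row of $M^{-1}$ maps $d$ further observations to Bernoulli$(p)$ bits, whereas every nonzero row vector maps uniform observations to uniform bits.
An algorithm that finds such a row would therefore contradict the first claim for $n+d$ observations.
\end{proof}

\section{Concluding Remarks}

We showed that a space spanned by independent sparse or small vectors is pseudorandom under the usual assumptions on noisy linear equations.
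This removes a separate hypothesis from the MDPC cryptosystem and from the matrix and module versions of NTRU, in the parameter ranges stated above.

The results are asymptotic, and they do not certify any parameter set used in practice. Three questions remain.
First, the LPN dimension in Theorem \ref{mdpc} is of order $w\log(n/w)$ rather than $n$. We therefore do not obtain the hypothesis of Misoczki et al.\ (2013) with its exact parameters, and we obtain no hardness for $w=O(\sqrt n)$. The counting bound in Section 2.4 shows that a better embedding alone cannot change this.
Second, our argument needs independent rows, so it does not cover quasi-cyclic MDPC codes.
Finally, it needs more than one row over $R$, so it does not cover the original NTRU problem of rank one.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\subsection*{Proof of Theorem \ref{chain}}

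For $0\le j\le d$, let $H_j$ be the law of a matrix with independent rows, the first $j$ from $Q$ and the others from $P$.
Let $a_j$ be the acceptance probability under $H_j$, so that $|a_0-a_d|=\varepsilon$.
Put $k^*=k$ if $V=R^n$, and $k^*=k+1$ otherwise.

Given an instance $(A,b)$ with $b=tA+e$, choose $j$ uniformly from $\{1,\dots,d\}$ and build a matrix $Z$ whose $j$th row is $b$, as follows.
\begin{enumerate}
\item[(a)] If $j\le k^*$, run the embedding on $A$ and use $X$ as the last $r$ rows. These rows come after row $j$, because $d-r\ge k^*$.
\item[(b)] If $j>k^*$ and $V=R^n$, use the rows $A_1,\dots,A_k$ of $A$ as the first $k$ rows. If $j>k^*$ and $V\ne R^n$, draw $u\sim Q$ and use $u,u+A_1,\dots,u+A_k$ as the first $k+1$ rows. In both cases these rows are iid from $Q$.
\end{enumerate}
Draw all remaining rows independently, from $Q$ before row $j$ and from $P$ after it. Apply the test to $Z$.

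Let $Z^\circ$ be $Z$ with $b$ replaced by $e$. The vector $e$ is independent of the other rows.
Hence $Z^\circ$ has law $H_{j-1}$ if $e\sim P$ and law $H_j$ if $e\sim Q$, up to the total variation error of the embedding in case (a).
Except on the event $GX\ne A$ in case (a), the vector $tA$ is a linear combination of rows other than row $j$.
Then $Z=TZ^\circ$ for an invertible $T$, and the test accepts $Z$ and $Z^\circ$ with the same probability.

Given $j$, the acceptance probability is therefore within $\delta$ of $a_{j-1}$ if $e\sim P$, and within $\delta$ of $a_j$ if $e\sim Q$.
Averaging over $j$ gives advantage at least $|\sum_j(a_{j-1}-a_j)|/d-2\delta=\varepsilon/d-2\delta$. \qed

\subsection*{Proof of Theorem \ref{embed}}

An \emph{$s$-matching} is a set of $s$ disjoint unordered pairs from $\{1,\dots,n\}$. Let $1_{ij}$ denote the binary row vector with support $\{i,j\}$.

\begin{lem}\label{match}
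Let $s\le n/32$, and let $x\in\F_2^n$ take its less frequent value at $m\le n/2$ positions.
The probability that $x_i=x_j$ for every pair $\{i,j\}$ of a uniform $s$-matching is at most $\exp(-sm/(3n))$.
\end{lem}

\begin{proof}
Draw $i_1,\dots,i_s$ and then their partners $j_1,\dots,j_s$, all without replacement.
Let $W$ count the indices among $i_1,\dots,i_s$ that belong to the $m$ positions.
Given these indices, their $W$ partners all belong to the same $m$ positions with probability at most $(m/(n-s))^W\le(2/3)^W$.
The expectation of a convex function of a sample sum is no larger without replacement than with replacement (Hoeffding, 1963, Theorem 4).
Thus $\mathrm E(2/3)^W\le(1-m/(3n))^s$.
\end{proof}

\begin{lem}\label{span}
Let $J\ge8rp$, $s\le n/32$, $Js=rw/4$ and $\kappa\le rp/400$.
Independently for $v=1,\dots,J$, declare $v$ good with probability at least $1/2$, and give each good $v$ a uniform $s$-matching $\mu_v$.
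Let $g_1,\dots,g_J\in\F_2^\kappa$ be uniform column vectors, independent of each other and of these choices.
Then the matrices $g_v1_{ij}$, for good $v$ and $\{i,j\}\in\mu_v$, span $V^\kappa$ except with probability at most $3n\exp(-rp/300)$.
\end{lem}

\begin{proof}
Put $\theta=n\exp(-rp/300)$. We may assume that $\theta\le1/2$.
For a nonzero $\lambda\in\F_2^\kappa$, the events that $v$ is good and $\langle\lambda,g_v\rangle=1$ are independent and have probability at least $1/4$.
By Hoeffding's inequality and a union bound, outside an event of probability at most $2^\kappa\exp(-J/32)\le\theta$,
\begin{equation}\label{code}
\#\{v\text{ good}:\langle\lambda,g_v\rangle=1\}\ge J/8\quad\text{for every }\lambda\ne0 .
\end{equation}
Fix the good indices and the $g_v$ so that this holds. The matchings are still independent and uniform.

Under the entrywise inner product, the annihilator of $V^\kappa$ consists of the matrices whose columns are all equal.
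If the span is a proper subspace of $V^\kappa$, there is therefore a matrix $\Lambda$ with columns $\lambda_1,\dots,\lambda_n$, not all equal, such that
\begin{equation}\label{dual}
\langle\lambda_i,g_v\rangle=\langle\lambda_j,g_v\rangle\quad\text{for all good }v\text{ and all }\{i,j\}\in\mu_v .
\end{equation}
After subtracting a most frequent column from every column, we may assume that zero is a most frequent column.
Let $a\ge1$ be the number of nonzero columns. There are at most $(n2^\kappa)^a$ such matrices.

Fix one of them. No column value occurs more than $n-a$ times, so at least $na$ ordered pairs $(i,j)$ have $\lambda_i\ne\lambda_j$.
Let $m_v\le n/2$ be the number of occurrences of the less frequent value in $(\langle\lambda_i,g_v\rangle)_{i\le n}$.
Applying Equation (\ref{code}) to each difference $\lambda_i-\lambda_j$ gives
\[
\sum_{v\text{ good}}2m_v(n-m_v)\ge\frac J8\,na,\qquad\text{and hence}\qquad\sum_{v\text{ good}}m_v\ge\frac{Ja}{16}.
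\]
By Lemma \ref{match}, Equation (\ref{dual}) holds with probability at most $\exp(-sJa/(48n))=\exp(-arp/192)$.
Since $(\ln2)/400-1/192<-1/300$, we have $n2^\kappa\exp(-rp/192)\le\theta$.
The union bound over $\Lambda$ is thus at most $\sum_{a\ge1}\theta^a\le2\theta$.
\end{proof}

\subsubsection*{Proof of part (i)}

Split $A$ into independent uniform blocks $A^{(\beta)},\dots,A^{(2)}\in V^\kappa$.
Start from $X\sim P^r$ and modify it in stages $h=\beta,\beta-1,\dots,2$.
Stage $h$ chooses a matrix $G^{(h)}$ and tries to arrange that $G^{(h)}X=A^{(h)}$.
The output $G$ is obtained by stacking these matrices.

\medskip\noindent\emph{Description of stage $h$.}
Divide the rows into $J=r/2^h$ consecutive groups of size $2^h$, and let $s=2^{h-2}w$.
For group $v$, let $y_v$ and $y_v'$ be the sums of the rows in its first and second half.
Let $I_v$ be the set of positions at which $(y_v,y_v')$ equals $(1,0)$, and let $I_v'$ be the set at which it equals $(0,1)$.
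Call $v$ good if both sets have at least $s$ elements.
For each good $v$, choose $\mu_v$ uniformly among the $s$-matchings all of whose pairs join $I_v$ to $I_v'$.
Draw independent uniform $g_v\in\F_2^\kappa$, and let the columns of $G^{(h)}$ equal $g_v$ on the first half of group $v$ and zero on the second half, so that
\[
G^{(h)}X=\sum_{v=1}^Jg_vy_v .
\]
Each $y_v$ is a sum of an even number of rows of weight $w$, and therefore $G^{(h)}X\in V^\kappa$.

For $\{i,j\}\in\mu_v$, a \emph{swap} exchanges columns $i$ and $j$ within the rows of group $v$.
It preserves every row weight and the group sum $y_v+y_v'$, and it adds $1_{ij}$ to $y_v$.
Different swaps act on disjoint sets of entries.
Let $\xi$ be a binary vector with one entry per swap, and let $\xi\cdot X$ be the result of performing the selected swaps. Then
\[
G^{(h)}(\xi\cdot X)=G^{(h)}X+\Phi(\xi),\qquad\Phi(\xi)=\sum_{v\text{ good}}\ \sum_{\{i,j\}\in\mu_v}\xi_{v,ij}\,g_v1_{ij}.
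\]
If the linear map $\Phi$ is onto $V^\kappa$, use Gaussian elimination to choose $\xi$ uniformly among the solutions of $\Phi(\xi)=A^{(h)}-G^{(h)}X$.
Otherwise the stage \emph{fails}, and we choose $\xi$ uniformly without constraint.
In both cases replace $X$ by $\xi\cdot X$.

\medskip\noindent\emph{The law of $X$ is preserved.}
Suppose that $X\sim P^r$ before the stage. It is independent of $A^{(h)}$, which has not yet been read.
Write $\mu$ for the set of good groups together with their matchings.
Given $X$, $\mu$ and the $g_v$, the right side of the linear system is uniform on $V^\kappa$.
So $\xi$ is uniform whether or not the stage fails, and given $\mu$ it is independent of $X$.

A swap exchanges $i$ and $j$ between $I_v$ and $I_v'$.
It preserves the sizes of these sets, and every pair of $\mu_v$ still joins one set to the other.
Hence $\mu$ has the same conditional probability given $\xi\cdot X$ as given $X$.
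The two matrices also have the same probability under $P^r$.
The conditional law of $X$ given $\mu$ is therefore invariant under every $\xi$, and $\xi\cdot X\sim P^r$.

\medskip\noindent\emph{Earlier equations are preserved.}
If $h'>h$, each half of a group of stage $h'$ is a union of groups of stage $h$.
Stage $h$ preserves the sum of each of its groups, so it does not change $G^{(h')}X$.

\medskip\noindent\emph{Failure is unlikely.}
Each half of a group contains $2s$ ones.
A given one shares its column with another one of the group with probability at most $2^hp\le1/8$.
By Markov's inequality, more than $s$ of the ones in a given half do so with probability at most $1/4$.
A one that is alone in its column contributes a position to $I_v$ or $I_v'$, according to its half.
Thus each group is good with probability at least $1/2$.

Different groups are independent. The law of a group and the rule for choosing its matching are invariant under permutations of the columns, so $\mu_v$ is a uniform $s$-matching given that $v$ is good.
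Finally, $2^hp\le1/8$ gives $J\ge8rp$ and $s\le n/32$, and $Js=rw/4$.
By Lemma \ref{span}, the stage fails with probability at most $3n\exp(-rp/300)$.
If no stage fails, then $GX=A$. \qed

\subsubsection*{Proof of part (ii)}

The matrix $G$ will have entries in $\Z_q$, so it acts separately on each of the $nN$ columns of coefficients.
We use the same $G$ for all of them, with independent randomness otherwise. Consider one column $x\in\Z_q^r$, with uniform target $a\in\Z_q^k$.

Divide the coordinates into $J=11k$ groups of size $\ell L$. In each group, give the multiplier $2^i$ to $L$ coordinates, for $i=0,\dots,\ell-1$.
Let $y_v$ be the corresponding weighted sum of the entries of $x$ in group $v$.
Draw independent uniform $g_1,\dots,g_J\in\Z_q^k$, and define $G$ by $Gx=\sum_vg_vy_v$.

Write $\chi=\alpha\,\mathrm{Uniform}\{0,1\}+(1-\alpha)\chi'$.
Sample $x$ with iid entries from this mixture, and call a coordinate \emph{free} if it came from the first component.
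With probability at least $1-\ell\exp(-\alpha L)\ge1/2$, a group has a free coordinate for every multiplier.
In that case select the first free coordinate for each multiplier. The selected entries are the binary digits of a uniform integer $z_v\in[0,2^\ell)$.
Call the group good if in addition $z_v<q$. The groups are independently good with probability at least $1/4$.

Condition on $G$, on which coordinates are free, on which groups are good, and on all entries except the selected entries of good groups.
The $z_v$ of the good groups are then iid uniform on $\Z_q$, and $Gx$ is a constant plus $\sum_{v\text{ good}}g_vz_v$.
If these $g_v$ generate $\Z_q^k$, replace the $z_v$ by a uniform solution of $Gx=a$, found by linear algebra over $\Z_q$. Otherwise leave $x$ unchanged.
Since $a$ is uniform, the new $z_v$ are again iid uniform.
For every $G$, the output matrix therefore has law exactly $P^r$.

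A set of $m$ uniform vectors fails to generate $\Z_q^k$ only if some nonzero linear form over the residue field vanishes on all of them.
This has probability at most $2^{k-m}$.
Averaging over the number $m$ of good groups gives at most $2^k(7/8)^{11k}\le2^{-k}$, and we sum over the $nN$ columns. \qed

\subsubsection*{Proof of part (iii)}

We use two facts about a lattice $\mathcal L\subset\mathbb R^\ell$ with a given basis whose Gram--Schmidt vectors have length at most $b$.
If $\sigma\ge b\sqrt{\ln(2\ell(1+1/\zeta))/\pi}$, the Gaussian mass of width $\sigma$ of every coset of $\mathcal L$ lies between $(1-\zeta)/(1+\zeta)$ and $1$ times that of $\mathcal L$ (Gentry et al., 2008).
If $\sigma\ge b\sqrt{\ln(2\ell+4)/\pi}$, the discrete Gaussian on any coset can be sampled in polynomial time (Brakerski et al., 2013, Lemma 2.3).

Let $g=(1,B,\dots,B^{\ell-1})$ and $\mathcal L=\{z\in\Z^\ell:\langle g,z\rangle\equiv0\bmod q\}$.
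With $u_i$ the unit vectors, a basis consists of $Bu_i-u_{i+1}$ for $i<\ell$, followed by $qu_1$.
The first $\ell-1$ vectors have length $\sqrt{B^2+1}$ and are orthogonal to $g$. The last Gram--Schmidt vector thus has length $q/|g|\le B$.
Our condition on $\sigma$ implies both conditions above with $b=\sqrt{B^2+1}$.

For a discrete Gaussian $z\in\Z^\ell$, it follows that $\langle g,z\rangle\bmod q$ is within total variation distance $2\zeta$ of uniform, and that we can sample $z$ given this residue.
Doing so for a uniform residue gives a vector within $2\zeta$ of the discrete Gaussian.
Take $G=I_k\otimes g$ and treat each of the $knN$ coefficients of $A$ in this way. Then $GX=A$ always, and the errors add to at most $2\zeta knN$. \qed

\subsection*{Proofs of Theorem \ref{mdpc} and Corollary \ref{asymp}}

The next lemma adapts the search-to-decision reductions of Fischer and Stern (1996) and Applebaum et al.\ (2009) to codes of even weight.
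We use the theorem of Goldreich and Levin (1989) in the following form.
Given $\varepsilon>0$ and oracle access to $\varphi:\F_2^k\to\F_2$, one can compute in time polynomial in $k/\varepsilon$ a list that, with probability at least $1/2$, contains every $t$ such that $\Pr_z(\varphi(z)=tz)\ge1/2+\varepsilon/4$.

\begin{lem}\label{search}
Consider fixed-weight sources and let $k\le n$. Given a test with advantage $\varepsilon$ for $\NC_k(P)$, one can solve $\LPN(k,n,p)$ with probability $(\varepsilon/n)^{O(1)}$, using $(n/\varepsilon)^{O(1)}$ steps and calls.
\end{lem}

\begin{proof}
Let $(A,b)$ be an LPN instance. The mode of the Binomial$(n,w/n)$ law is $w$, so the noise $e$ has weight $w$ with probability at least $1/(n+1)$. Condition on this event, so that $e\sim P$.
Replace the last column of $A$ by the sum of the other columns, and the last entry of $b$ by $w$ plus the sum of the other entries, modulo $2$.
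Now $A$ is uniform on $V^k$, and $b=tA+e$ holds with the same $t$ and $e$.

Write $D\in\{0,1\}$ for the output of the test. By guessing a sign, we may assume that $D=1$ is more likely under $P$ than under $Q$.
Draw uniform row vectors $y\in V$ and $u\in\F_2^k$, and fix the coins of the test at random.
For a column vector $z\in\F_2^k$, define
\[
A_z=A+zy,\qquad\varphi(z)=1-D(A_z,\;b+uA_z).
\]
For fixed $t$ and $z$, the matrix $A_z$ is uniform on $V^k$ and independent of $y$, and
\[
b+uA_z=(t+u)A_z+e+(tz)\,y .
\]
The test therefore receives an instance with noise from $P$ if $tz=0$, and from $Q$ if $tz=1$.
For every $t\ne0$ and uniform $z$, it follows that $\varphi(z)=tz$ with probability at least $1/2+\varepsilon/2$.
With probability at least $\varepsilon/2$ over everything except $z$, the function $\varphi$ then agrees with $z\mapsto tz$ on a fraction at least $1/2+\varepsilon/4$ of its inputs.
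Compute the Goldreich--Levin list, add the zero vector, and output a random member.
\end{proof}

To prove Theorem \ref{mdpc}, let $\beta$ be as in Theorem \ref{embed}(i), and let $r$ be the largest multiple of $2^\beta$ that does not exceed $d/2$.
Since $2^\beta\le1/(8p)\le d/9600$, we have $r\ge d/3$.
Thus $\kappa=\lfloor dp/1200\rfloor$ is admissible, and $(\beta-1)\kappa$ is the number $k$ in Equation (\ref{kdef}).
We obtain an $(r,k,\delta)$-embedding with $\delta\le3n^2\exp(-dp/900)$.
Also $k\le d/1200$, so $d\ge r+k+1$.
The hypothesis on $\varepsilon$ gives $\varepsilon\ge4d\delta$.
Theorem \ref{chain} now gives advantage at least $\varepsilon/(2d)$ for $\NC_k(P)$, and Lemma \ref{search} proves the first claim.

If $w$ is odd, $Q^d$ is the law of a uniform matrix conditioned on its vector of row sums being all ones.
Multiplication by a suitable invertible matrix turns this into the conditional law given any other nonzero vector of row sums.
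An invariant test has the same acceptance probability under all these laws, and the zero vector has probability $2^{-d}$. This proves the second claim. \qed

\medskip
In Corollary \ref{asymp}, both $dp$ and $k$ are $\Omega(\sqrt n)$. Hence the threshold on $\varepsilon$ is negligible and $n$ is polynomial in $k$.
An efficient invariant test with non-negligible advantage would, by Theorem \ref{mdpc}, solve $\LPN(k,n,p)$ efficiently with inverse polynomial probability for infinitely many $k$.
Since $\eta(k)\le p$, this contradicts Assumption \ref{lpn}. \qed

\subsection*{Proof of Theorem \ref{iid}}

Repeat the proof of Theorem \ref{chain}, now adding the row $C_i$ to row $i$ whenever that row is drawn from $P$, and using $b+C_j$ as row $j$.
Uniform rows are unaffected by shifts, so case (b) needs no other change.
In case (a), let $C'$ consist of the last $r$ rows of $C$.
Choose $G$ first and run the embedding on $A-GC'$, which is uniform and independent of $G$.
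Use $X+C'$ as the last $r$ rows.
When the embedding succeeds we have $G(X+C')=A$, and the rest of the argument is unchanged. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{-1.5em}\setlength{\leftskip}{1.5em}\setlength{\parskip}{2pt}

\noindent\hspace{-1.5em}Alekhnovich, M. (2003), ``More on Average Case vs Approximation Complexity,'' \emph{FOCS}.

Applebaum, B., Ishai, Y., and Kushilevitz, E. (2009), ``Cryptography with Constant Input Locality,'' \emph{Journal of Cryptology}, 22.

Bangachev, K., Bresler, G., Tiegel, S., and Vaikuntanathan, V. (2024), ``Near-Optimal Time-Sparsity Trade-Offs for Solving Noisy Linear Equations,'' arXiv:2411.12512.

Blum, A., Furst, M., Kearns, M., and Lipton, R. (1993), ``Cryptographic Primitives Based on Hard Learning Problems,'' \emph{CRYPTO}.

Boneh, D., Lewi, K., Montgomery, H., and Raghunathan, A. (2013), ``Key Homomorphic PRFs and Their Applications,'' \emph{CRYPTO}.

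Brakerski, Z., Langlois, A., Peikert, C., Regev, O., and Stehl\'e, D. (2013), ``Classical Hardness of Learning with Errors,'' \emph{STOC}.

Brakerski, Z., Lyubashevsky, V., Vaikuntanathan, V., and Wichs, D. (2019), ``Worst-Case Hardness for LPN and Cryptographic Hashing via Code Smoothing,'' \emph{EUROCRYPT}.

Cheon, J. H., Kim, D., Kim, T., and Son, Y. (2019), ``A New Trapdoor over Module-NTRU Lattice and its Application to ID-Based Encryption,'' IACR ePrint 2019/1468.

Chuengsatiansup, C., Prest, T., Stehl\'e, D., Wallet, A., and Xagawa, K. (2020), ``ModFalcon: Compact Signatures Based on Module-NTRU Lattices,'' \emph{AsiaCCS}.

Faug\`ere, J.-C., Gauthier-Uma\~na, V., Otmani, A., Perret, L., and Tillich, J.-P. (2013), ``A Distinguisher for High-Rate McEliece Cryptosystems,'' \emph{IEEE Transactions on Information Theory}, 59.

Felderhoff, J., Pellet-Mary, A., and Stehl\'e, D. (2022), ``On Module Unique-SVP and NTRU,'' \emph{ASIACRYPT}.

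Fischer, J.-B., and Stern, J. (1996), ``An Efficient Pseudo-Random Generator Provably as Secure as Syndrome Decoding,'' \emph{EUROCRYPT}.

Genise, N., Gentry, C., Halevi, S., Li, B., and Micciancio, D. (2019), ``Homomorphic Encryption for Finite Automata,'' \emph{ASIACRYPT}.

Gentry, C., Peikert, C., and Vaikuntanathan, V. (2008), ``Trapdoors for Hard Lattices and New Cryptographic Constructions,'' \emph{STOC}.

Goldreich, O., and Levin, L. A. (1989), ``A Hard-Core Predicate for All One-Way Functions,'' \emph{STOC}.

Goldwasser, S., and Micali, S. (1984), ``Probabilistic Encryption,'' \emph{Journal of Computer and System Sciences}, 28.

Hoeffding, W. (1963), ``Probability Inequalities for Sums of Bounded Random Variables,'' \emph{Journal of the American Statistical Association}, 58.

Hoffstein, J., Pipher, J., and Silverman, J. H. (1998), ``NTRU: A Ring-Based Public Key Cryptosystem,'' \emph{ANTS}.

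Jain, A., Lin, H., and Saha, S. (2024), ``A Systematic Study of Sparse LWE,'' IACR ePrint 2024/1589.

Matteson, D. S., and Tsay, R. S. (2013), ``Independent Component Analysis via Distance Covariance,'' arXiv:1306.4911.

McEliece, R. J. (1978), ``A Public-Key Cryptosystem Based on Algebraic Coding Theory,'' \emph{DSN Progress Report}, 42-44.

Micciancio, D., and Peikert, C. (2012), ``Trapdoors for Lattices: Simpler, Tighter, Faster, Smaller,'' \emph{EUROCRYPT}.

Misoczki, R., Tillich, J.-P., Sendrier, N., and Barreto, P. S. L. M. (2013), ``MDPC-McEliece: New McEliece Variants from Moderate Density Parity-Check Codes,'' \emph{ISIT}.

Painsky, A., Rosset, S., and Feder, M. (2018), ``Linear Independent Component Analysis over Finite Fields: Algorithms and Bounds,'' arXiv:1809.05815.

Peikert, C. (2010), ``An Efficient and Parallel Gaussian Sampler for Lattices,'' \emph{CRYPTO}.

Pellet-Mary, A., and Stehl\'e, D. (2021), ``On the Hardness of the NTRU Problem,'' \emph{ASIACRYPT}.

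Regev, O. (2009), ``On Lattices, Learning with Errors, Random Linear Codes, and Cryptography,'' \emph{Journal of the ACM}, 56.

Stehl\'e, D., and Steinfeld, R. (2011), ``Making NTRU as Secure as Worst-Case Problems over Ideal Lattices,'' \emph{EUROCRYPT}.

Tillich, J.-P. (2018), ``The Decoding Failure Probability of MDPC Codes,'' arXiv:1801.04668.

Yeredor, A. (2011), ``Independent Component Analysis over Galois Fields of Prime Order,'' \emph{IEEE Transactions on Information Theory}, 57.

\endgroup
\end{document}
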